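\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\varpi}
\newcommand{\ih}{\hat{i}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}

\title[Relative periodic solutions in the three-body problem]{Relative periodic solutions in the planar three-body problem with arbitrary masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Once the angular momentum $\om$ is fixed and rotations are factored out, the planar three-body problem is a Hamiltonian system with three degrees of freedom and non-compact energy surfaces. For arbitrary positive masses and energy $h<0$, we prove that every component of the energy surface carries infinitely many periodic orbits whenever $-2h\om^2$ exceeds its value at Lagrange's relative equilibrium. Binary collisions are regularized. There is no small parameter, and no symmetry or genericity assumption. The proof uses the involution created by the regularization of a binary collision. It gives periodic orbits of mean index about $4k$, whose action exceeds that of an isolated binary by an amount of order $k^{1/3}$. Finitely many orbits and their iterates cannot produce such a sequence.
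\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the planar Newtonian three-body problem
\begin{equation}\label{eq:newton}
m_j\ddot q_j=\nabla_{q_j}U(q),\qquad U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|},\qquad q_1,q_2,q_3\in\cc,
\end{equation}
with masses $m_1,m_2,m_3>0$ and center of mass at the origin.

Fix an energy $h<0$ and an angular momentum $\om\ne0$. Triple collisions are then impossible, and we continue solutions through binary collisions by the regularization of Levi-Civita. Let $\M(h,\om)$ be the regularized level set of the two integrals, taken modulo rotations. It is five-dimensional and non-compact. A solution is called a \textit{relative periodic solution} if it projects to a non-constant periodic orbit in $\M(h,\om)$. Two such solutions are counted as distinct when these periodic orbits have different images.

Up to scaling, the flow on $\M(h,\om)$ depends only on the masses and on $-2h\om^2$. The topology of $\M(h,\om)$ changes at the values that this quantity takes at the relative equilibria \cite{Smale}. The smallest of these values belongs to Lagrange's equilateral solution, and the other three to Euler's collinear solutions. Our main result covers everything beyond the smallest one.

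\begin{thm}\label{thm:main}
Let $m_1,m_2,m_3>0$ be arbitrary, and suppose that
\begin{equation}\label{eq:range}
-2h\om^2>\frac{(m_1m_2+m_2m_3+m_3m_1)^3}{m_1+m_2+m_3}.
\end{equation}
Then every connected component of $\M(h,\om)$ contains infinitely many distinct relative periodic solutions.
\end{thm}

\begin{remark}
The range \eqref{eq:range} contains all Hill-stable levels, on which $\M(h,\om)$ is disconnected. It also contains the singular levels of Euler's solutions, and an interval of levels on which one component contains all three types of binary. The theorem has two limitations. We do not prove that the solutions avoid binary collisions. We also obtain nothing when \eqref{eq:range} fails, because Hill's region is then the whole shape sphere and the action used below is not single-valued.
\end{remark}

Periodic solutions of \eqref{eq:newton} have been sought since Poincar\'e \cite{Poincare}, who continued them from the limit of two small masses. To our knowledge, infinitely many of them on one level $\M(h,\om)$ have been obtained only in perturbative regimes. Examples are the planetary and lunar regimes (see \cite{Fejoz}), very large angular momentum \cite{GMPS}, and very small angular momentum with suitable masses \cite{Moeckel,MM15}. Action minimization \cite{CM,Chen} needs no small parameter, but it prescribes the period and the rotation angle rather than a non-zero value of $h\om^2$.

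With two degrees of freedom much more is known. Hu, Qiao and Yu \cite{HQY} combined Franks' theorem \cite{Franks} with the volume formula of \cite{CHHL} to find infinitely many relative periodic orbits for symmetric perturbations of the Kepler problem. Their examples include the spatial isosceles three-body problem with a small mass ratio, a system studied earlier in \cite{HLOSY}. The smallness assumption was removed for the isosceles problem in \cite{HLOQS}, and for pyramidal problems in \cite{HOQY}. For the planar circular restricted problem, infinitely many periodic orbits exist for all mass ratios and all energies below the first critical value \cite{Retro}. These proofs rely on return maps of surfaces or on embedded contact homology. Neither tool applies to a non-compact energy surface of dimension five.

We use instead the end of $\M(h,\om)$ in which two bodies, say the first two, form a binary and the third is far away. Put
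\begin{equation}\label{eq:a}
\alpha=m_1m_2\sqrt{\frac{m_1m_2}{m_1+m_2}},\qquad a=\frac{4\pi\alpha}{\sqrt{-2h}}.
\end{equation}
Thus $a$ is the action of two revolutions of an isolated binary with energy $h$. In Section \ref{sec:reg} we realize a fourfold cover of each component of $\M(h,\om)$ as an energy surface in $\rr^6$. A periodic orbit $\gamma$ on the cover has an action $A(\gamma)$ and a mean Maslov-type index $\ih(\gamma)$. Theorem \ref{thm:main} is a consequence of the following estimate.

\begin{thm}\label{thm:action}
Assume \eqref{eq:range}, and consider the component of $\M(h,\om)$ that contains the collisions of the bodies $1$ and $2$. There is $C>1$ such that, for every large integer $k$, its cover contains a periodic orbit $\gamma_k$, possibly iterated, with
\[
4k-4\le\ih(\gamma_k)\le4k+2,\qquad C^{-1}k^{1/3}\le A(\gamma_k)-ka\le Ck^{1/3}.
\]
\end{thm}

The ratio $A/\ih$ does not change under iteration. For the orbits $\gamma_k$ it tends to $a/4$ and stays strictly larger than $a/4$, so infinitely many of them are distinct. The excess $k^{1/3}$ is the order of the action of an outer Kepler ellipse whose period is of order $k$.

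Together with the results on the isosceles problem, Theorem \ref{thm:main} also gives the following statement in space.

\begin{coro}\label{coro:space}
If two of the masses are equal, the spatial three-body problem has infinitely many relative periodic solutions for every energy $h<0$ and every angular momentum of length $\om>0$, except possibly for one value of $h\om^2$.
\end{coro}

\begin{remark}
Several ingredients of the proof are borrowed. The cover is that of Lema\^itre \cite{Lemaitre,MM13}. The minimax values are $\zz_2$-equivariant versions, in the spirit of \cite{FR}, of those of Ekeland--Hofer \cite{EH} and Viterbo \cite{Viterbo}. Hamiltonians that vary only in a thin shell go back to Hofer and Zehnder \cite{HZ}. Unions of cylinders were used by Gutt and Hutchings \cite{GH} to estimate $S^1$-equivariant capacities. Bounding the period by the index in order to reach a prescribed energy is an idea of Ginzburg and G\"urel \cite{GG}. Deducing multiplicity from minimax values just above a linear sequence goes back to Bangert \cite{Bangert} and Hingston \cite{Hingston}. What we add is the use of the regularizing involution at a Keplerian end, and the estimates for the three-body problem that make it effective.
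\end{remark}

Section \ref{sec:reg} reduces and regularizes the problem, and places the resulting domain between an ellipsoid and a union of two cylinders. In Section \ref{sec:bound} we bound the size and period of a periodic orbit by its action and index. Section \ref{sec:minimax} proves a general existence theorem for Hamiltonians with an involution. The results stated above are proved in Section \ref{sec:proof}. The facts we need about the Maslov-type index are collected in the Appendix.

\section{The regularized three-body problem}\label{sec:reg}

By scaling we assume from now on that $h=-1/8$, so that $a=8\pi\alpha$. Constants may depend on the masses and on $\om$.

\subsection{Reduction}
The configurations with center of mass zero form a complex plane of dimension two, with Hermitian product $\langle q,q'\rangle=\sum m_jq_j\bar q_j'$. Let $\rho=\langle q,q\rangle^{1/2}$. The projectivization $\pp\cong\cc P^1$ is the shape sphere. It carries the Fubini--Study metric, three collision points, and the function $\tilde U=\rho U$. The critical points of $\tilde U$ are Euler's three saddles and Lagrange's two minima, and $(\min\tilde U)^2$ is the right-hand side of \eqref{eq:range}.

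For the pair $\{1,2\}$ the normalized Jacobi coordinates are
\[
x=\sqrt{\tfrac{m_1m_2}{m_1+m_2}}\,(q_2-q_1),\qquad
y=\sqrt{\tfrac{(m_1+m_2)m_3}{m_1+m_2+m_3}}\Big(q_3-\tfrac{m_1q_1+m_2q_2}{m_1+m_2}\Big).
\]
They satisfy $\rho^2=|x|^2+|y|^2$ and $U=\alpha/|x|+V(x,y)$. The function $V$ is homogeneous of degree $-1$, and it is smooth and positive where $|x/y|$ is small. The other two pairs have analogous coordinates, each with its own $\alpha$ and $V$.

The Hopf bundle $\{\rho=1\}\to\pp$ is trivial over the complement of one Lagrange point. Choose a section $\mathsf s$ over this complement such that, near each collision point, the coordinate $y$ of that pair is real and positive. This is achieved by multiplying any section by a suitable phase function. Write $q=\rho e^{i\vartheta}\mathsf s(\xi)$ with $\xi\in\pp$, and set $p_\vartheta=\om$. The reduced Hamiltonian is
\begin{equation}\label{eq:H}
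H=\frac{p_\rho^2}{2}+\frac{|\eta|_{FS}^2+\om^2}{2\rho^2}-\frac{\tilde U(\xi)}{\rho},
\qquad \eta=p_\xi-\theta,\quad \theta=\om\operatorname{Re}\langle d\mathsf s,i\mathsf s\rangle .
\end{equation}
Near a collision we may instead use the coordinates $(x,y)\in\cc\times\rr_+$ of $\rho\,\mathsf s(\xi)$. In these,
\begin{equation}\label{eq:HJacobi}
H=\frac{|p_x|^2}{2}+\frac{p_y^2}{2}+\frac{(\om-\ell)^2}{2y^2}-\frac{\alpha}{|x|}-V(x,y),\qquad \ell=\operatorname{Im}(\bar xp_x).
\end{equation}

Put $r=\sqrt\rho$ and introduce Sundman's function
\begin{equation}\label{eq:S}
S=\frac{\rho p_\rho^2}{2}+\frac{\om^2}{2\rho}+\frac\rho8=\frac{p_r^2+r^2}{8}+\frac{\om^2}{2r^2}.
\end{equation}
It is proper on the half-plane $r>0$, and its minimum is $|\om|/2$. The equation $H=h$ reads $S+|\eta|_{FS}^2/(2\rho)=\tilde U$. Hence $\M(h,\om)$ projects onto Hill's region
\[
\mathcal H=\{\tilde U\ge|\om|/2\}\subset\pp,
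\]
in which we include the collision points. Condition \eqref{eq:range} says exactly that $\mathcal H$ misses the Lagrange points. So $\mathsf s$ is defined on a neighborhood of $\mathcal H$. This is the only use we make of \eqref{eq:range}.

Away from collisions, the projection to $\mathcal H$ is proper and its fibers are three-spheres or points. Thus the components of $\M(h,\om)$ correspond to those of $\mathcal H$. Each of them contains a collision, because $\tilde U$ has no local maximum. We fix a component $\mathcal O$ of $\mathcal H$, and label the bodies so that it contains the collision of $1$ and $2$. We also fix an open neighborhood $\mathcal O'$ of $\mathcal O$, inside the domain of $\mathsf s$, with $\mathcal O'\cap\mathcal H=\mathcal O$.

\subsection{Regularization}
Let $\Gamma\cong\zz_2^2$ be the group of diagonal matrices in $SO(3)$. The quotient $\mathbb S^2/\Gamma$ is a Riemann sphere with three branch values. Identify it conformally with $\pp$ so that these values are the collision points, and so that $\pm\mathbf e_3$ lie over the collision of $1$ and $2$. This gives a branched cover $\Lambda:\mathbb S^2\to\pp$ of degree four. Near each of the six points $\pm\mathbf e_j$ there is a holomorphic coordinate $w$ with $(x/y)\circ\Lambda=w^2$. The half-turn about that point sends $w$ to $-w$.

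From now on $\xi$ denotes a point of $\mathbb S^2$, and all objects are pulled back by $\Lambda$. Near the six rays $\rr_+\times\{\pm\mathbf e_j\}$ we have coordinates
\[
z=r(1+|w|^4)^{-1/4},\qquad u=zw,\qquad\text{so that}\quad x=u^2,\quad y=z^2 .
\]
Their conjugate momenta are $\zeta=2zp_y$ and $v=2\bar up_x$. In particular $\ell=\frac12\operatorname{Im}(\bar uv)$.

\begin{lemma}\label{lem:embed}
There is a $\Gamma$-equivariant diffeomorphism $\rr_+\times\mathbb S^2\to\rr^3\setminus\{0\}$ with the following property. For each $\mathbf n=\pm\mathbf e_j$ and all $\xi$ near $\mathbf n$, it sends $(r,\xi)$ to the point with coordinates $(u,z)$ in an orthonormal frame whose third vector is $\mathbf n$.
\end{lemma}

\begin{proof}
The differential of $w$ at $\mathbf n$ is a similarity. Choose the frame so that it is a positive multiple of the identity. Then $\xi\mapsto(w,1)/|(w,1)|$ is a germ of a diffeomorphism of $\mathbb S^2$ that fixes $\mathbf n$ and commutes with the half-turn. Linear interpolation in the tangent chart joins it to the identity through germs with the same properties. Cutting off the generating vector field by an even function extends the germ to an equivariant diffeomorphism supported near $\mathbf n$.

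Do this at $\mathbf e_1,\mathbf e_2,\mathbf e_3$ and transport the result by $\Gamma$. Then multiply the resulting map of $\mathbb S^2$ by $r$ times a positive $\Gamma$-invariant function that equals $|(w,1)|(1+|w|^4)^{-1/4}$ near the six points.
\end{proof}

Choose a smooth $\Gamma$-invariant function $\tau$ on $\mathbb S^2$ that equals $|w|^2(1+|w|^4)^{-1/2}$ near the six points and is positive elsewhere. Near the six rays we have $\rho\tau=|u|^2$. The pulled-back Fubini--Study metric is $4|w|^2|dw|^2/(1+|w|^4)^2$ there. Dividing it by $\tau$ therefore gives a smooth Riemannian metric on $\mathbb S^2$. Its norm on covectors satisfies $|\eta|^2=\tau|\eta|^2_{FS}$. The function $W=\tau\tilde U$ equals $\alpha+|u|^2V$ near the six points, so it is smooth and positive on $\mathbb S^2$. Put $W_0=\min W$. Since $\theta$ is pulled back from $\pp$, there is $C_0$ with
\begin{equation}\label{eq:theta}
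|\theta|^2\le C_0\tau\quad\text{on }\Lambda^{-1}(\mathcal O).
\end{equation}

The regularized Hamiltonian is
\begin{equation}\label{eq:K}
K=\rho\tau(H-h)=\tau(\xi)S+\frac{|\eta|^2}{2r^2}-W(\xi).
\end{equation}
It is smooth and $\Gamma$-invariant on $T^*(\rr_+\times\Lambda^{-1}(\mathcal O'))$. Near the six rays, \eqref{eq:HJacobi} gives
\begin{equation}\label{eq:Kcone}
K=\frac{|u|^2+|v|^2}{8}-\alpha+|u|^2\Big(\frac{\zeta^2}{8z^2}+\frac{(\om-\ell)^2}{2z^4}-V(u^2,z^2)\Big).
\end{equation}
This is the regularization of Levi-Civita, with new time $s$ given by $dt=\rho\tau\,ds$. On $K^{-1}(0)$ we have $(u,v)\neq0$, so $\Gamma$ acts freely there. The quotient $K^{-1}(0)/\Gamma$ is the component of $\M(h,\om)$ over $\mathcal O$.

By the cotangent lift of the map in Lemma \ref{lem:embed}, we regard the domain of $K$ as an open subset of $\rr^6=\{(P,Q)\}$. The action of a loop is $A(\gamma)=\int_\gamma P\cdot dQ$. Write
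\[
X=(P_1,P_2,Q_1,Q_2),\qquad Y=(P_3,Q_3),\qquad \Omega=\{K\le0\}.
\]
The half-turn about $\mathbf e_3$ shows that $K$ is invariant under
\[
\iota(X,Y)=(-X,Y).
\]

For each point $\pm\mathbf e_j$ over $\mathcal O$ we call the set $\{|w|<w_0\}$ a \textit{cone}. We take $w_0\le1$ so small that the cones are disjoint, lie over $\mathcal O$, and are contained in the regions where the local formulas above hold. By homogeneity we may also assume that, in the cones,
\begin{equation}\label{eq:V}
\beta_0\le yV\le\beta_1,\qquad -y^2\partial_yV\ge\beta_0
\end{equation}
for some constants $\beta_0,\beta_1>0$.

\subsection{Comparison with an ellipsoid and two cylinders}

\begin{lemma}\label{lem:ends}
There are constants $C_1,z_0>0$ for which the following statements hold.
\begin{enumerate}
\item[(a)] The part of $\Omega$ outside the cones is compact. In the cones, $(u,v)$ is bounded on $\Omega$.
\item[(b)] Let $0<\ep\le1$. At every point of $\Omega$ with $\pi|X|^2>a+\ep$ we have $|P_3|\le C_1$ and $|Q_3|\le C_1\ep^{-1/2}$.
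\item[(c)] Every point with $|X|^2\le16\alpha$, $P_3^2\le2\beta_0$ and $Q_3\ge z_0$ lies in the cone around $\mathbf e_3$, and satisfies
\[
8K\le|v|^2+\big(1-4\beta_0Q_3^{-2}\big)|u|^2-8\alpha .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Omega$ lies over the compact set $\Lambda^{-1}(\mathcal O)$. Outside the cones $\tau$ has a positive lower bound there, so \eqref{eq:K} bounds $S$ and then $\eta$. In a cone, \eqref{eq:Kcone} and \eqref{eq:V} give
\begin{equation}\label{eq:upper}
|u|^2+|v|^2-8\alpha\le\frac{|u|^2}{z^2}(8\beta_1-\zeta^2)\quad\text{on }\Omega .
\end{equation}
Since $|u|\le z$, this proves (a).

In the cones around $\pm\mathbf e_1$ and $\pm\mathbf e_2$ we have $|Q_3|\le|u|$ and $|P_3|\le|v|$. So by (a), $Y$ is bounded on $\Omega$ outside the cones around $\pm\mathbf e_3$. In those two cones $|X|^2=|u|^2+|v|^2$ and $Y=\pm(\zeta,z)$. If $\pi|X|^2>a+\ep$ there, then \eqref{eq:upper} gives $\zeta^2<8\beta_1$ and $\ep z^2\le8\pi\beta_1|u|^2$. This proves (b).

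In (c), take $z_0$ so large that $|u|/z<w_0$ and $(\om-\ell)^2/(2z^4)\le\beta_0/(4z^2)$. Then the bracket in \eqref{eq:Kcone} is at most $-\beta_0/(2z^2)$.
\end{proof}

Statement (c) is where the attraction of the distant body enters.

\begin{prop}\label{prop:sandwich}
There is $C>1$ with the following property. For every large integer $k$ there are a symplectomorphism $\Psi$ of $\rr^6$ commuting with $\iota$, a point $Y_0\in\rr^2$ and numbers $a',b,c>0$ such that
\begin{gather*}
\{k\pi|X|^2+\pi|Y|^2\le c\}\subset\Psi(\{K<0\}),\\
\Psi(\Omega)\subset\{\pi|X|^2<a'\}\cup\{\pi|Y-Y_0|^2<b\},\\
ka+C^{-1}k^{1/3}\le c\le ka'+b\le ka+Ck^{1/3}.
\end{gather*}
\end{prop}

\begin{proof}
Put $\ep=k^{-2/3}$ and $\delta=\kappa k^{-2/3}$, where $\kappa>0$ is a small constant. Set
\[
c=ka(1+\delta/2),\qquad a'=(a+2\ep)(1+\delta),\qquad b=5C_1^2k^{1/3}.
\]
These numbers satisfy the last line of the statement.

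Define $X'$ from $X$ by multiplying $(P_1,P_2)$ by $\sqrt{1+\delta}$ and dividing $(Q_1,Q_2)$ by $\sqrt{1+\delta}$. Consider the half-strip and the rectangle
\[
Z_2=\{P_3^2<2\beta_0,\ Q_3>2C_1k^{1/3}\},\qquad Z_1=Z_2\cap\{Q_3^2<2\beta_0/\delta\}.
\]
On $Z_1$ we have $(1+\delta)(1-4\beta_0Q_3^{-2})\le(1+\delta)(1-2\delta)\le(1+\delta)^{-1}$. For large $k$, Lemma \ref{lem:ends}(c) therefore shows that $K<0$ in each of the two cases
\begin{equation}\label{eq:cases}
Y\in Z_1,\ \ \pi|X'|^2<a(1+\delta);\qquad\quad Y\in Z_2,\ \ \pi|X'|^2<\frac a{1+\delta}.
\end{equation}

The area of $Z_2$ is infinite, and that of $Z_1$ is $2\sqrt{2\beta_0}\,(\sqrt{2\beta_0/\kappa}-2C_1)k^{1/3}$. Fix $\kappa$ so small that the latter exceeds $2ka\delta=2a\kappa k^{1/3}$. Choose smooth closed disks $D_1\subset Z_1$ and $D_2\subset Z_2$ of areas $2ka\delta$ and $c$, with $D_1$ in the interior of $D_2$. Choose a third disk $D_0$ of area $b$, disjoint from $D_2$, whose interior contains the rectangle $\{|P_3|\le C_1,\ |Q_3|\le C_1k^{1/3}\}$.

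There is an area-preserving diffeomorphism $\psi$ of the plane that maps $D_1$ and $D_2$ onto round disks centered at $0$, and $D_0$ onto a round disk, whose center we call $Y_0$. To obtain it, move the three disks onto round disks of the same areas by a compactly supported isotopy. Then correct the area form by Moser's argument \cite{Moser}, using a vector field tangent to the three circles. Put $\Psi(X,Y)=(X',\psi(Y))$.

The second inclusion follows from Lemma \ref{lem:ends}(b), since $|X'|^2\le(1+\delta)|X|^2$. For the first, suppose that $k\pi|X'|^2+\pi|\psi(Y)|^2\le c$. Then $Y\in D_2$. If $Y\in D_1$, we have $\pi|X'|^2\le a(1+\delta/2)$. Otherwise $\pi|\psi(Y)|^2\ge2ka\delta$, and so $\pi|X'|^2\le a(1-3\delta/2)$. In both cases \eqref{eq:cases} applies.
\end{proof}

\section{Estimates of the size and the period}\label{sec:bound}

The set $\Omega$ is not compact, so we cut it off with Sundman's function. Let $\chi$ be a smooth convex function that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. For $L>0$ put
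\[
K_L=K+\chi(S-L),\qquad \Omega_L=\{K_L\le0\}\subset\Omega .
\]
By \eqref{eq:K}, $S$ and $\eta$ are bounded on $\Omega_L$, so $\Omega_L$ is compact. The function $K_L$ is $\iota$-invariant and convex in the momenta. With $\hat\tau=\tau+\chi'(S-L)\ge0$, its equations of motion include
\begin{equation}\label{eq:motion}
r'=\frac{\hat\tau p_r}{4},\qquad p_r'=-\hat\tau\Big(\frac r4-\frac{\om^2}{r^3}\Big)+\frac{|\eta|^2}{r^3},\qquad \xi'=\frac{\eta^\sharp}{r^2},
\end{equation}
where $\eta^\sharp$ is the vector dual to $\eta$.

Throughout this section $\gamma\subset\Omega_L$ is a non-constant orbit of $K_L$ with period $T$, not necessarily minimal, and with energy $K_L=e$. Along $\gamma$ the function $\hat\tau$ does not vanish identically. Otherwise $\xi$ would stay at a branch point, and \eqref{eq:motion} would give $\eta=0$ and make $\gamma$ constant. Hence
\[
\Sigma=\int_0^T\frac{\hat\tau}{r^2}\,ds>0 .
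\]
For a solution of \eqref{eq:newton}, $\Sigma$ is the integral of $dt/\rho^2$. The next lemma is an estimate of Bonnet--Myers type, obtained by rescaling the triangle without changing its shape.

\begin{lemma}\label{lem:index}
$\ih(\gamma)\ge|\om|\Sigma/(2\pi)$.
\end{lemma}

\begin{proof}
Fix an integer $m\ge1$. For an $mT$-periodic loop $\tilde\gamma$ and an $mT$-periodic function $\lambda$, let
\[
\mathcal A(\tilde\gamma,\lambda)=A(\tilde\gamma)-\int_0^{mT}\lambda\,\big(K_L(\tilde\gamma)-e\big)\,ds .
\]
The pair $(\gamma,1)$ is a critical point, and so is $(\gamma\circ g,g')$ for each reparametrization $g$. Therefore $(f\gamma',f')$ lies in the kernel of the Hessian $D^2\mathcal A$ at $(\gamma,1)$, for every $mT$-periodic function $f$.

Put $\sigma(s)=\int_0^s\hat\tau r^{-2}$. Given a smooth $m\Sigma$-periodic function $\phi(\sigma)$, let $\lambda=1+\ep\phi(\sigma(s))$. Let $\gamma_\ep$ be any smooth variation of $\gamma$ whose position is $(\lambda r,\xi)$. Its momenta $\tilde p_r$ and $\tilde\eta$ are arbitrary. Since $\chi$ lies above its tangent lines, at all points over $\xi(s)$ we have
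\[
K_L-e\ge\hat\tau(s)S+\frac{|\eta|^2}{2r^2}-\hat W(s).
\]
Here $\hat\tau(s)$ is evaluated on $\gamma$, and $\hat W(s)$ is the number for which equality holds at $\gamma(s)$. So the integrand of $\mathcal A(\gamma_\ep,\lambda)$ is at most
\[
\tilde p_r(\lambda r)'-\frac{\lambda\hat\tau\tilde p_r^2}{8}+\tilde\eta(\xi')-\frac{|\tilde\eta|^2}{2\lambda r^2}+\theta(\xi')-\hat\tau\Big(\frac{\lambda^3r^2}{8}+\frac{\om^2}{2\lambda r^2}\Big)+\lambda\hat W .
\]
By \eqref{eq:motion}, $(\lambda r)'=\hat\tau(\lambda p_r/4+\ep\phi_\sigma/r)$. Maximizing over $\tilde p_r$ and $\tilde\eta$ gives the upper bound
\[
\frac{2\hat\tau}{\lambda}\Big(\frac{\lambda p_r}{4}+\frac{\ep\phi_\sigma}{r}\Big)^2+\frac{\lambda|\eta|^2}{2r^2}+\theta(\xi')-\hat\tau\Big(\frac{\lambda^3r^2}{8}+\frac{\om^2}{2\lambda r^2}\Big)+\lambda\hat W .
\]
This bound also holds where $\hat\tau=0$, and it is an equality when $\ep=0$. The coefficient of $\ep^2$ in it is
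\[
\frac{\hat\tau}{r^2}\Big(2\phi_\sigma^2-\frac{\om^2}{2}\phi^2-\frac{3r^4}{8}\phi^2\Big).
\]
Consequently, for every vector field $\delta\gamma$ along $\gamma$ with position component $\phi\,r\partial_r$,
\begin{equation}\label{eq:hess}
D^2\mathcal A\,[\delta\gamma,\phi\circ\sigma]\le\int_0^{m\Sigma}\big(4\phi_\sigma^2-\om^2\phi^2\big)\,d\sigma ,
\end{equation}
where the left-hand side is the Hessian quadratic form evaluated on the pair $(\delta\gamma,\phi\circ\sigma)$.

The right-hand side is negative definite on the trigonometric polynomials with frequencies less than $|\om|/2$. Those that also satisfy $\int_0^{mT}\phi\circ\sigma\,ds=0$ form a space of dimension at least $m|\om|\Sigma/(2\pi)-2$. For such $\phi$ the function $f(s)=\int_0^s\phi\circ\sigma$ is periodic. Hence the left-hand side of \eqref{eq:hess} equals $D^2\mathcal A\,[\delta\gamma-f\gamma',0]$, which is the form \eqref{eq:form} of the Appendix with $B=D^2K_L(\gamma)$. For $\phi\neq 0$ this form is thus negative on every field with position component $\delta Q=\phi\,r\partial_r-fQ'$, whatever its momentum component. In particular the linear map $\phi\mapsto\delta Q$ is injective.

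Now add a small positive multiple of the identity to the momentum block of $B$. This makes the block positive definite and can only decrease the form. By (I3) of the Appendix, the index of the modified system over $m$ periods is at least $m|\om|\Sigma/(2\pi)-2$. Divide by $m$ and let $m\to\infty$. Then remove the modification, using the continuity in (I1).
\end{proof}

\begin{prop}\label{prop:bound}
For every $d>0$ there is $C(d)>0$, independent of $L$, with the following property. If $-W_0/2\le e\le0$, $A(\gamma)\le d$ and $\ih(\gamma)\le d$, then
\[
\max_\gamma S\le C(d),\qquad T\le C(d),\qquad A(\gamma)\ge-C(d).
\]
\end{prop}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $d$, independently of $L$.

\textit{Step 1: integral bounds.} By Lemma \ref{lem:index}, $\Sigma$ is bounded. By \eqref{eq:theta} and \eqref{eq:motion}, $|\theta(\xi')|\le(|\eta|^2+C_0\tau)/(2r^2)$. Hence
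\[
A(\gamma)=\int_0^T\Big(\frac{\hat\tau p_r^2}{4}+\frac{|\eta|^2}{r^2}+\theta(\xi')\Big)ds\ge\int_0^T\Big(\frac{\hat\tau p_r^2}{4}+\frac{|\eta|^2}{2r^2}\Big)ds-\frac{C_0\Sigma}{2}.
\]
This bounds $A(\gamma)$ from below, and it bounds $\int\hat\tau p_r^2$ and $\int|\eta|^2r^{-2}$ from above. By the Cauchy--Schwarz inequality,
\[
\int_0^T\frac{|r'|}{r}\,ds\le\frac14\Big(\Sigma\int_0^T\hat\tau p_r^2\,ds\Big)^{1/2}.
\]
So $\max r/\min r$ is bounded.

\textit{Step 2: $\min r\le r_*$ for a constant $r_*$.} Suppose that $r>r_*$ along $\gamma$, with $r_*$ large. By Lemma \ref{lem:ends}(a), $\gamma$ stays in one cone, where $(u,v)$ is uniformly bounded and $y\ge r_*^2/\sqrt2$. Use the canonical coordinates $(v,u,p_y,y)$. By \eqref{eq:HJacobi} and \eqref{eq:V},
\[
\partial_yK=|u|^2\Big(-\partial_yV-\frac{(\om-\ell)^2}{y^3}\Big)\ge\frac{\beta_0|u|^2}{2y^2}.
\]
We have $\rho^2=y^2+|u|^4$ and $\rho p_\rho=yp_y+\ell_1$, where $\ell_1=\frac12\operatorname{Re}(\bar uv)$. Differentiating \eqref{eq:S} gives
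\[
\partial_yS=\Big(\frac\rho y-\frac y{2\rho}\Big)p_\rho^2-\frac{\ell_1p_\rho}{y}+\frac y\rho\Big(\frac18-\frac{\om^2}{2\rho^2}\Big)\ge-\frac{\ell_1^2}{2y^2}+\frac y\rho\Big(\frac18-\frac{\om^2}{2\rho^2}\Big)>0 .
\]
Thus $p_y'=-\partial_yK-\chi'\,\partial_yS\le0$, with equality only where $\hat\tau=0$. This contradicts periodicity.

\textit{Step 3: $S$ is bounded.} If $r^2<2|\om|$ along $\gamma$, then \eqref{eq:motion} gives $p_r'\ge0$ and $p_r'\not\equiv0$, which is impossible. So $\max r^2\ge2|\om|$. With Steps 1 and 2, this shows that $r$ and $1/r$ are bounded. Then \eqref{eq:motion} and Step 1 bound $\int|p_r'|$. Since $\int\hat\tau p_r=0$, the function $p_r$ vanishes somewhere. Hence $p_r$ is bounded, and so is $S$.

\textit{Step 4: $T$ is bounded.} By convexity, $\chi(S-L)\le\chi'(S-L)S$. The equation $K_L=e$ now gives
\[
\frac{W_0}{2}\le W+e\le\hat\tau S+\frac{|\eta|^2}{2r^2}.
\]
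The integral of the right-hand side over $[0,T]$ is bounded by Steps 1 and 3.
\end{proof}

\section{Hamiltonian systems with an involution}\label{sec:minimax}

This section is independent of the three-body problem. Its goal is the following result on $\rr^6=\rr^4\times\rr^2$.

\begin{thm}\label{thm:minimax}
Let $F\ge0$ be a smooth compactly supported function with $F(-X,Y)=F(X,Y)$. Let $k\ge1$ be an integer, and let $a',b,c>0$. Suppose that
\begin{enumerate}
\item[(i)] $F\ge c$ on $\{k\pi|X|^2+\pi|Y|^2\le c\}$;
\item[(ii)] $\operatorname{supp}F\subset\{\pi|X|^2<a'\}\cup\{\pi|Y-Y_0|^2<b\}$.
\end{enumerate}
Then the Hamiltonian $-F$ has a $1$-periodic orbit $\gamma$, possibly constant, with
\[
c\le A(\gamma)+F(\gamma)\le ka'+b,\qquad \ih(\gamma)\le4k+2 .
\]
Moreover $\ih(\gamma)\ge4k-4$, unless $X\equiv0$ along $\gamma$.
\end{thm}

\subsection{Equivariant minimax values}
Identify $\rr^{2n}$ with $\cc^n$ through $Z=P+iQ$. Let $\iota$ change the sign of some of the complex coordinates, possibly none. A smooth $\iota$-invariant function $G$ is \textit{admissible} if $R=G+\frac\pi2|Z|^2$ is bounded and has bounded gradient.

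Let $E_N$ be the space of loops $\gamma(t)=\sum_{|l|\le N}\gamma_le^{2\pi ilt}$. Let $E^-$ be the subspace spanned by the modes $l\le0$. Its dimension is $2n(N+1)$. On $E_N$ consider the $\iota$-invariant function
\[
\Phi(\gamma)=A(\gamma)+\int_0^1G(\gamma)\,dt=\pi\sum_{|l|\le N}\big(l-\tfrac12\big)|\gamma_l|^2+\int_0^1R(\gamma)\,dt .
\]
This is a non-degenerate quadratic form with negative space $E^-$, plus a bounded function with bounded gradient. Write $\Phi^c=\{\Phi\le c\}$, and write $\Phi^{-\infty}$ for $\Phi^c$ when $c$ is very negative.

Let $H^*_\iota$ denote Borel equivariant cohomology with coefficients in $\zz_2$. Then $H^*_\iota(\mathrm{pt})=\zz_2[\mathsf t]$ with $\deg\mathsf t=1$. Restriction to $E^-$ identifies $H^*_\iota(E_N,\Phi^{-\infty})$ with $H^*_\iota(E^-,E^-\setminus\{0\})$. This is the free $\zz_2[\mathsf t]$-module generated by the Thom class $\Theta$, of degree $2n(N+1)$. For $j\ge0$ define
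\[
c_{j,N}(G)=\inf\big\{c:\ \mathsf t^j\Theta\text{ has non-zero image in }H^*_\iota(\Phi^c,\Phi^{-\infty})\big\}.
\]

\begin{lemma}\label{lem:values}
These numbers are finite and have the following properties.
\begin{enumerate}
\item[(a)] If $G\le G'$, then $c_{j,N}(G)\le c_{j,N}(G')$.
\item[(b)] If $G(X,Y)=G_1(X)+G_2(Y)$ with $G_1,G_2$ admissible, and $\iota$ acts trivially on $Y$, then $c_{j,N}(G)\le c_{j,N}(G_1)+c_{0,N}(G_2)$.
\item[(c)] Let $E'\perp E^-$ be a real subspace of dimension $j$ on which $\iota=-1$. If $\Phi\ge c$ on $(E^-\oplus E')^\perp$, then $c_{j,N}(G)\ge c$.
\item[(d)] Every sequence $N\to\infty$ has a subsequence along which $c_{j,N}(G)$ tends to $A(\gamma)+G(\gamma)$, for a $1$-periodic orbit $\gamma$ of $-G$ with $\ih(\gamma)\le j+2n$. Moreover $\ih(\gamma)\ge j$, unless $\iota\gamma(t)=\gamma(t)$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Phi$ satisfies the Palais--Smale condition and has a compact critical set, so the infimum is finite. Part (a) follows from the inclusion of the sublevel sets.

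For (b), take $c_1>c_{j,N}(G_1)$ and $c_2>c_{0,N}(G_2)$. The product of the pairs $(\Phi_1^{c_1},\Phi_1^{-\infty})$ and $(\Phi_2^{c_2},\Phi_2^{-\infty})$ is contained in $(\Phi^{c_1+c_2},\Phi^{-\infty})$. On this product $\mathsf t^j\Theta$ restricts to $\mathsf t^j\Theta_1\times\Theta_2$, which is non-zero by the K\"unneth formula.

For (c), put $E''=(E^-\oplus E')^\perp$. The equivariant Euler class of $E'$ is $\mathsf t^j$. So the Thom class of the pair $(E_N,E_N\setminus E'')$ restricts to $\mathsf t^j\Theta$ on $(E_N,\Phi^{-\infty})$, as one sees by restricting further to $E^-$. For $c'<c$ we have $\Phi^{c'}\subset E_N\setminus E''$. Hence this class vanishes on $(\Phi^{c'},\Phi^{-\infty})$.

For (d), put $D=2n(N+1)+j$. We first claim that $\Phi$ has a critical point $\gamma_N$ at the level $c_{j,N}(G)$ whose Morse index $m^-$ and nullity $m^0$ satisfy
\begin{equation}\label{eq:morse}
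m^-\le D,\qquad\text{and}\qquad m^-+m^0\ge D\quad\text{unless }\iota\gamma_N=\gamma_N .
\end{equation}
Consider first an invariant Morse function. The class $\mathsf t^j\Theta$ becomes non-zero when the minimax level is crossed, so the relative cohomology across this level is non-zero in degree $D$. A free pair of critical points contributes only in degree $m^-$. A fixed critical point contributes only in degrees at least $m^-$. This proves \eqref{eq:morse} in that case. In general, approximate $\Phi$ in $C^2$ by invariant Morse functions that agree with it outside a fixed compact set \cite{Wasserman}. The minimax values converge. The alternative \eqref{eq:morse} passes to a limit of critical points, because $m^-$ is lower semicontinuous and $m^-+m^0$ is upper semicontinuous.

The critical point equations are
\[
2\pi\big(l-\tfrac12\big)(\gamma_N)_l+(\nabla R\circ\gamma_N)_l=0,\qquad|l|\le N .
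\]
They bound $\gamma_N$ in $W^{1,2}$. So a subsequence converges uniformly and in $W^{1/2,2}$ to a $1$-periodic orbit $\gamma$ of $-G$, and the critical values converge to $A(\gamma)+G(\gamma)$.

The matrices $-D^2G(\gamma_N)$ converge uniformly to $B=-D^2G(\gamma)$. For small $\ep>0$ the systems $B\pm\ep I$ are non-degenerate. Comparing Hessians and using (I2) of the Appendix, we get for large $N$
\[
n(2N+1)+i(B-\ep I)\le m^-\le m^-+m^0\le n(2N+1)+i(B+\ep I).
\]
By \eqref{eq:morse}, $i(B-\ep I)\le j+n$. If $\gamma$ is not fixed by $\iota$, then neither is $\gamma_N$ for large $N$, and so $i(B+\ep I)\ge j+n$. Apply (I1) and let $\ep\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:minimax}}
Choose $s_0>\max\{2c,a'\}$ so large that $\operatorname{supp}F$ lies in the open polydisk $\{\pi|X|^2<s_0,\ \pi|Y|^2<s_0\}$, and the disk $\{\pi|Y-Y_0|^2\le b\}$ lies in $\{\pi|Y|^2<s_0\}$. Let $g$ be smooth, with $g=0$ on $[0,s_0]$, with $0<g'\le\frac12$ on $(s_0,\infty)$, and with $g'=\frac12$ near infinity. Then
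\[
G=F-g(\pi|X|^2)-g(\pi|Y|^2)
\]
is admissible. Outside the closed polydisk, the time-one map of $-G$ rotates $X$ or $Y$ through an angle of size in $(0,\pi]$. So every $1$-periodic orbit of $-G$ lies in the closed polydisk, and is an orbit of $-F$ on which $G=F$. Put $j=4k-4$. By Lemma \ref{lem:values}(d) it suffices to prove that
\[
c\le c_{j,N}(G)\ \text{ for }N\ge k,\qquad \limsup_{N\to\infty}c_{j,N}(G)\le ka'+b .
\]

\textit{The lower bound.} We have $G\ge c-k\pi|X|^2-\pi|Y|^2$ everywhere. In the polydisk this follows from (i) and $F\ge0$. Outside it, this follows from $g(s)\le s/2$ and $s_0>2c$. Let $E'$ be spanned by the modes $1\le l\le k-1$ of $X$, so that $\dim E'=j$. A loop in $(E^-\oplus E')^\perp$ has only modes $l\ge k$ in $X$ and modes $l\ge1$ in $Y$. It therefore satisfies
\[
A(\gamma)\ge\int_0^1\big(k\pi|X|^2+\pi|Y|^2\big)dt .
\]
Hence $\Phi(\gamma)\ge c$, and Lemma \ref{lem:values}(c) applies.

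\textit{The upper bound.} Choose smooth convex non-increasing functions $f_1,f_2\ge0$ on $[0,\infty)$, with zero sets $[a',\infty)$ and $[b,\infty)$. By (ii), after multiplying them by a large constant we have
\[
F\le f_1(\pi|X|^2)+f_2(\pi|Y-Y_0|^2),\qquad f_1'(0)<-k,\qquad f_2'(0)<-1 .
\]
Put $G_1=f_1(\pi|X|^2)-g(\pi|X|^2)$ and $G_2=f_2(\pi|Y-Y_0|^2)-g(\pi|Y|^2)$. By Lemma \ref{lem:values}(a) and (b),
\[
c_{j,N}(G)\le c_{j,N}(G_1)+c_{0,N}(G_2).
\]

The $1$-periodic orbits of $-G_1$ are of three kinds.
\begin{itemize}
\item The origin, whose mean index is $4|f_1'(0)|>4k$.
\item The constants with $a'\le\pi|X|^2\le s_0$, for which $A+G_1=0$.
\item The circles on a sphere $\pi|X|^2=s$ where $l=-f_1'(s)$ is a positive integer. By (I4) their mean index is $4l$. By convexity, $A+G_1=ls+f_1(s)\le la'$.
\end{itemize}
Lemma \ref{lem:values}(d) with $n=2$ selects an orbit of mean index at most $j+4=4k$. Hence $\limsup c_{j,N}(G_1)\le ka'$. For $G_2$ it selects an orbit of mean index at most $2$, and the same list gives $\limsup c_{0,N}(G_2)\le b$. \qed

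\section{The existence of infinitely many relative periodic solutions}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:action}]
Fix a large $k$, and take $\Psi,Y_0,a',b,c$ from Proposition \ref{prop:sandwich}. Put
\[
d=\max\{4k+2,\ ka'+b\},\qquad M=d+C(d)+2,
\]
with $C(d)$ as in Proposition \ref{prop:bound}. Let $\mathcal E$ be the preimage under $\Psi$ of the ellipsoid $\{k\pi|X|^2+\pi|Y|^2\le c\}$. Choose $L>C(d)$ so large that $S\le L$ on the compact set $\mathcal E$. Then $K_L=K<0$ on $\mathcal E$.

Since $\Omega_L$ is compact, the critical values of $K_L$ in $(-\infty,0]$ form a closed set of measure zero. For each large integer $\nu$ we can therefore choose an interval $[e_\nu^-,e_\nu^+]\subset(-1/\nu,0)$ of regular values. Choose a smooth function $f_\nu$ such that
\begin{itemize}
\item $f_\nu=M$ on $(-\infty,e_\nu^-]$, $f_\nu=0$ on $[e_\nu^+,\infty)$, and $f_\nu'<0$ in between;
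\item $f_\nu'<-C(d)$ wherever $1/\nu\le f_\nu\le M-1$.
\end{itemize}
Extend $f_\nu\circ K_L\circ\Psi^{-1}$ by zero to $\rr^6$. For large $\nu$ this function satisfies the hypotheses of Theorem \ref{thm:minimax}. The map $\Psi$ preserves actions, mean indices and the plane $\{X=0\}$. So $-f_\nu\circ K_L$ has a $1$-periodic orbit $\gamma^\nu$ with
\begin{equation}\label{eq:window}
c\le A(\gamma^\nu)+f_\nu(K_L(\gamma^\nu))\le ka'+b,\qquad\ih(\gamma^\nu)\le4k+2 ,
\end{equation}
and with $\ih(\gamma^\nu)\ge4k-4$ unless $X\equiv0$ along it.

For a constant orbit the middle term in \eqref{eq:window} is $0$ or $M$, and both values are excluded. So $\gamma^\nu$ is non-constant and lies on a level $K_L=e_\nu\in(e_\nu^-,e_\nu^+)$. After a linear change of time it is an orbit of $K_L$ of period $T_\nu=-f_\nu'(e_\nu)$. By (I4) its mean index is unchanged. Proposition \ref{prop:bound} applies to it and has three consequences.

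First, $S\le C(d)<L$ along $\gamma^\nu$. So $\gamma^\nu$ is an orbit of $K$ itself.

Second, \eqref{eq:Kcone} gives $K=-\alpha$ on $\{X=0\}$, whereas $e_\nu\to0$. So $\ih(\gamma^\nu)\ge4k-4$ for large $\nu$.

Third, $f_\nu(e_\nu)\le d+C(d)<M-1$ and $|f_\nu'(e_\nu)|=T_\nu\le C(d)$. By the choice of $f_\nu$, this forces $f_\nu(e_\nu)<1/\nu$.

The orbits $\gamma^\nu$ lie in the compact set $\Omega_L$ and have bounded periods. A subsequence therefore converges smoothly to a closed orbit $\gamma_k$ of $K$ on $K^{-1}(0)$. By \eqref{eq:window},
\[
c\le A(\gamma_k)\le ka'+b .
\]
In particular $\gamma_k$ is not constant, even if $0$ is a critical value of $K$. By (I1), $4k-4\le\ih(\gamma_k)\le4k+2$. The bounds on $c$ and $ka'+b$ in Proposition \ref{prop:sandwich} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every component of $\M(h,\om)$ contains the collisions of some pair. So Theorem \ref{thm:action} applies to it after the bodies are relabeled. It gives a constant $C'>1$ such that, for large $k$,
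\[
\frac{1}{C'k^{2/3}}\le\frac{A(\gamma_k)}{\ih(\gamma_k)}-\frac a4\le\frac{C'}{k^{2/3}} .
\]
Thus the ratio $A/\ih$ takes infinitely many values on the orbits $\gamma_k$. Both $A$ and $\ih$ are multiplied by $m$ when an orbit is traversed $m$ times. Hence $K^{-1}(0)$ contains infinitely many periodic orbits with different images. At most four of them project to the same orbit in $K^{-1}(0)/\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:space}]
Planar solutions are spatial solutions, so Theorem \ref{thm:main} covers the range \eqref{eq:range}. Outside this range, $-2h\om^2$ is smaller than its value at the symmetric Euler relative equilibrium. The energy surface of the isosceles problem then contains an Euler orbit with eccentricity in $(0,1)$. By \cite[Corollary 1.3 and Theorem 1.8]{HLOQS}, every such surface carries infinitely many periodic orbits, except possibly the one that separates the compact surfaces from the non-compact ones.
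\end{proof}

\section{Appendix. Properties of the Maslov-type index}

We write Hamilton's equations on $\rr^{2n}=\{(P,Q)\}$ as $\dot Z=J\nabla H(Z)$, where $J(P,Q)=(-Q,P)$. Let $B(t)$ be a continuous $T$-periodic family of symmetric matrices. Denote by $i_m(B)$ the Maslov-type index of the fundamental solution of $\dot Z=JB(t)Z$ on $[0,mT]$, as defined in \cite{Long}. Put $i(B)=i_1(B)$ and $\ih(B)=\lim i_m(B)/m$. For a periodic orbit $\gamma$ of $H$ we set $\ih(\gamma)=\ih(D^2H(\gamma))$. The system is \textit{non-degenerate} if it has no non-zero $T$-periodic solution. On $mT$-periodic fields $\delta Z=(\delta P,\delta Q)$, its quadratic form is
\begin{equation}\label{eq:form}
\int_0^{mT}\big(2\,\delta P\cdot\delta\dot Q-B\,\delta Z\cdot\delta Z\big)\,dt .
\end{equation}
We use the following standard facts.

\begin{enumerate}
\item[(I1)] The mean index is a continuous, conjugation-invariant, homogeneous quasimorphism on the universal cover of $\mathrm{Sp}(2n)$, and $|i(B)-\ih(B)|\le n$. In particular $\ih(B)$ is continuous in $B$ for the uniform norm. See \cite{BG,Long}.

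\item[(I2)] Let $T=m=1$ and let $B$ be non-degenerate. For all large $N$, the restriction of \eqref{eq:form} to $E_N$ is non-degenerate and has Morse index $n(2N+1)+i(B)$. See \cite{FQ} and \cite[Chapters 2 and 3]{Abbondandolo}.

\item[(I3)] Suppose that the momentum block of $B$ is positive definite. Then $i_m(B)$ is the Morse index of the form in $\delta Q$ obtained by maximizing \eqref{eq:form} over $\delta P$. See \cite{Duistermaat} and \cite[Section 7.3]{Long}.

\item[(I4)] The mean index of a periodic orbit is preserved by symplectomorphisms of $\rr^{2n}$. It is also preserved when $H$ is replaced by $f\circ H$, with $f'>0$ on the orbit, and time is rescaled accordingly. For $H=\pi|Z|^2$, the mean index over a time interval of length $l$ is $2nl$.
\end{enumerate}

The invariance statements in (I4) follow from (I1). A symplectomorphism of $\rr^{2n}$ changes the linearized flow by a conjugation and a contractible loop. Passing to $f\circ H$ multiplies it by the shears $I+tf''\,J\nabla H\otimes dH$. These are unipotent, so the path they form has mean index zero. Over $m$ periods the two mean indices therefore differ by an amount bounded independently of $m$, and by homogeneity they are equal.

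\end{document}
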